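\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dx}{\partial_x}
\newcommand{\dy}{\partial_y}
\newcommand{\dv}{\partial_v}
\newcommand{\dt}{\partial_t}
\newcommand{\ds}{\partial_s}
\newcommand{\J}{\mathcal{J}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\br}{\bar{\rho}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title[Asymptotic behavior for NLS below the cubic power]{Asymptotic behavior of large solutions to \\ the defocusing Schr\"odinger equation \\ below the cubic power}
\author{Claude}
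\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q55, 35B40}
\keywords{long-range nonlinearity, modified scattering, large data, wave packets}

\begin{document}

\begin{abstract}
We study the one-dimensional equation
\[
i\dt u+\tfrac12\dx^2u=|u|^{2\sigma}u
\]
in the subcritical long-range case $0<\sigma<1$, for arbitrary data $u_0\in H^1$ with $xu_0\in L^2$.
For every such $\sigma$, we show that the rescaled modulus of the solution converges strongly, at a polynomial rate, to an asymptotic profile.
We also show that there is an absolute constant $\sigma_0<1$ such that modified scattering holds for all these solutions when $\sigma_0<\sigma<1$.
No smallness, analyticity, or non-vanishing condition is imposed.
The proof combines testing by wave packets with a power improvement of the pseudo-conformal estimate.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Cauchy problem for the defocusing nonlinear Schr\"odinger equation
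\begin{equation}\label{NLS}
i\dt u+\frac12\dx^2u=|u|^{2\sigma}u,\qquad u(0)=u_0,
\end{equation}
where $x\in\R$ and $\sigma>0$.
For $u_0\in\Sigma:=\{f\in H^1(\R)\colon xf\in L^2(\R)\}$ there is a unique solution $u\in C(\R;\Sigma)$, and it conserves the mass $\|u\|_{L^2}^2$ and the energy
\[
H(u):=\int_\R\Big\{\frac12|\dx u|^2+\frac1{1+\sigma}|u|^{2+2\sigma}\Big\}dx;
\]
see \cite{Caz03}.
We are interested in the behavior of $u$ as $t\to\infty$.

The cubic power $\sigma=1$ is critical for this question.
For $1<\sigma<2$, Tsutsumi and Yajima \cite{TY84} proved that every such solution scatters in $L^2$, and Burq et al.\ \cite{BGTV23} obtained scattering in $H^1$.
For $\sigma\le1$, no nonzero solution scatters \cite{Str74,Bar84}.
At $\sigma=1$ a logarithmic phase correction appears.
Ozawa \cite{Oza91} constructed modified wave operators, and Hayashi and Naumkin \cite{HN98} proved modified scattering for small data (see also \cite{IT15}).
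Deift and Zhou \cite{DZ03} treated large data in $\Sigma$ by complete integrability.

Much less is known for $\sigma<1$.
Asymptotic formulas in subcritical problems have been obtained for small data in restricted analytic classes; see \cite{HKN99}.
For general data, the pseudo-conformal law of Ginibre and Velo \cite{GV79} gives
\begin{equation}\label{known}
\|\J u(t)\|_{L^2}\lesssim t^{1-\frac\sigma2},\qquad
\|u(t)\|_{L^{2+2\sigma}}^{2+2\sigma}\lesssim t^{-\sigma},
\end{equation}
where $\J:=x+it\dx$.
Carles, Carrapatoso, and Hillairet \cite{CCH22} deduced from such bounds that the rescaled density $t|u(t,tv)|^2$ converges in a weak topology.
To our knowledge, this is the best previous description of general solutions.
It does not exclude persistent oscillation or concentration of the density, and it gives no information on the phase.
We prove strong convergence for all $0<\sigma<1$, and we determine the phase for $\sigma$ in a fixed interval below $1$.

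To see what should be expected, write
\begin{equation}\label{defw}
u(t,x)=t^{-\frac12}e^{i\phi(t,x)}w\Big(t,\frac xt\Big),\qquad \phi(t,x):=\frac{x^2}{2t}-\frac\pi4 .
\end{equation}
Then $\|\J u\|_{L^2}=\|\dv w\|_{L^2}$, and $w=w(t,v)$ satisfies
\begin{equation}\label{eqw}
i\dt w+\frac1{2t^2}\dv^2w=t^{-\sigma}|w|^{2\sigma}w .
\end{equation}
If the second term is dropped, $|w|$ is independent of $t$ and the phase grows like $t^{1-\sigma}$.
Dropping this term requires a bound on $\dv w$.
Even when $w$ is small in $L^\infty$, the usual energy estimate gives only $\|\dv w\|_{L^2}\lesssim\exp(Ct^{1-\sigma})$.
The bound \eqref{known} is polynomial, but it leaves an error of the same size as the nonlinear term.

\subsection{Main result}

Our first theorem covers the whole subcritical range.

\begin{thm}\label{thm1}
Let $0<\sigma_*<1$.
There exists $\delta=\delta(\sigma_*)\in(0,1)$ with the following property.
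For every $\sigma\in[\sigma_*,1)$ and $u_0\in\Sigma$, there is a unique nonnegative function $A\in L^2\cap L^{2+2\sigma}$ such that, for $t\ge1$,
\begin{gather}
\|\J u(t)\|_{L^2}\lesssim t^{1-\frac\sigma2-\delta},\qquad
\big\||w(t)|^{1+\sigma}-A^{1+\sigma}\big\|_{L^2}\lesssim t^{-\delta},\label{main1}\\
\Big\||u(t,x)|-t^{-\frac12}A\Big(\frac xt\Big)\Big\|_{L^2_x}\lesssim t^{-\frac25\delta}.\label{main2}
\end{gather}
The profile satisfies $\|A\|_{L^2}=\|u_0\|_{L^2}$ and $\|vA\|_{L^2}^2=2H(u_0)$.
Moreover, with
\[
\Phi(t,v):=\frac{t^{1-\sigma}}{1-\sigma}A(v)^{2\sigma},
\]
we have, for $1\le t\le t'$,
\begin{equation}\label{main3}
\big\|w(t')e^{i\Phi(t')}-w(t)e^{i\Phi(t)}\big\|_{L^2}
\lesssim\Big(t^{-\delta}+\int_t^{t'}\tau^{-\sigma(1+\delta)}d\tau\Big)^{\frac\sigma{1+2\sigma}}.
\end{equation}
The implicit constants may depend on $\sigma_*$, $\sigma$, and $u_0$.
\end{thm}

The exponent $\delta$ does not depend on the data and does not degenerate as $\sigma\to1$.
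This leads to modified scattering below the cubic power.

\begin{thm}\label{thm2}
There exists an absolute constant $\sigma_0\in(\frac12,1)$ with the following property.
Let $\sigma_0<\sigma<1$.
Then there is $\kappa=\kappa(\sigma)>0$ such that, for every $u_0\in\Sigma$, there is a unique $W\in L^2\cap L^{2+2\sigma}$ satisfying
\[
u(t,x)=t^{-\frac12}W\Big(\frac xt\Big)\exp\Big(i\phi(t,x)-i\frac{t^{1-\sigma}}{1-\sigma}\Big|W\Big(\frac xt\Big)\Big|^{2\sigma}\Big)+\mathrm{err}_x
\]
with $\|\mathrm{err}_x\|_{L^2}\lesssim t^{-\kappa}$ for $t\ge1$.
We have $|W|=A$.
In frequency space,
\[
\widehat u(t,\xi)=W(\xi)\exp\Big(-\frac i2t\xi^2-i\frac{t^{1-\sigma}}{1-\sigma}|W(\xi)|^{2\sigma}\Big)+\mathrm{err}_\xi ,
\]
where $\|\mathrm{err}_\xi\|_{L^2}\lesssim t^{-\kappa}$ and $\|\xi\,\mathrm{err}_\xi\|_{L^2}\to0$ as $t\to\infty$.
\end{thm}

The corresponding statements for $t\to-\infty$ follow by considering $\ol{u(-t,x)}$.

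\begin{rmk}
For every $\sigma\in(0,1)$, the estimate \eqref{main3} identifies the phase increment on the interval $t\le t'\le t+t^{\sigma(1+\delta/2)}$, which is much longer than the nonlinear time scale $t^\sigma$.
The formula in Theorem \ref{thm2} is not expected to hold for all $\sigma$.
Formally, a phase $S$ of size $t^{1-\sigma}$ contributes $t^{-2}(\dv S)^2\sim t^{-2\sigma}$ to $\dt S$, and this is not integrable if $\sigma\le\frac12$.
\end{rmk}

\begin{rmk}
The proof is constructive, but we do not compute $\delta$ or $\sigma_0$.
We do not prove the pointwise bound $\|u(t)\|_{L^\infty}\lesssim t^{-1/2}$, and we do not treat higher dimensions.
\end{rmk}

\subsection{Outline of the proof}

We use testing by wave packets, a method introduced by Ifrim and Tataru \cite{IT15} and applied to KdV-type equations by Harrop-Griffiths \cite{HG16} and Okamoto \cite{Oka18}.
As in \cite{Oka18}, the argument has two parts: a bound on a vector field, and an ordinary differential equation for the pairing $\gamma(t,v)$ of $u$ with a packet moving along $x=vt$.
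Our packets have width $t^{\sigma/2}$, the length at which dispersion and nonlinearity balance, instead of the linear width $t^{1/2}$.
The relative error in the equation for $\gamma$ is then governed by
\begin{equation}\label{defK}
K(t):=t^{\sigma-2}\|\J u(t)\|_{L^2}^2 ,
\end{equation}
for which \eqref{known} gives only $K\lesssim1$.
The main task is to prove that $K$ decays like a power of $t$.

In \S\ref{S:energy}, we write the pseudo-conformal law as a dissipation identity in which $K$ is the dissipated quantity, and we construct the weak limit $\rho_\infty$ of $\rho=|w|^2$.

In \S\ref{S:decay}, we show that, on average in time, the dissipation also controls the excess of the potential energy of $\rho$ over that of $\rho_\infty$.
The reason is that a density fluctuation sets the solution in motion if sound has time to cross it.
The speed of sound depends on the density, which is not known to be bounded from above or below.
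We therefore localize at a length chosen pointwise from the solution.
This makes all constants independent of the solution, and gives \eqref{main1}.

Several tools in \S\ref{S:decay} come from earlier work.
The local identity is a version of the bilinear virial identities of Planchon and Vega \cite{PV09} and Colliander, Grillakis, and Tzirakis \cite{CGT09}.
Its multiplier is of the type used for pressure estimates in compressible flow \cite{Lio98}.
We compare densities by the relative entropy of \cite{Daf79}, and our local length is similar to the critical radius of Shen \cite{She95}.
The new step is Proposition \ref{prop:obs}.

In \S\ref{S:packet}, we derive the equation for $\gamma$.
In \S\ref{S:proof}, we prove the two theorems.

\subsection{Notation}

We assume $u_0\ne0$ and $\sigma_*\le\sigma<1$.
In \S\S\ref{S:energy}--\ref{S:decay}, constants depend only on $\sigma_*$ unless another dependence is indicated.
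In \S\S\ref{S:packet}--\ref{S:proof}, they may also depend on $\sigma$ and $u_0$.
The Fourier transform $\mathcal F f=\widehat f$ is unitary, and $B(y,r):=(y-r,y+r)$.
Set
\[
q:=1+\frac2\sigma,\qquad \beta:=\frac{1+\sigma}2,\qquad
F(a):=\frac{a^{1+\sigma}}{1+\sigma},\qquad \V(\rho):=\int_\R F(\rho).
\]
For $a,b\ge0$, let $F(a|b):=F(a)-F(b)-b^\sigma(a-b)$.
By homogeneity and Taylor's formula,
\begin{equation}\label{relF}
F(a|b)\sim(a^\beta-b^\beta)^2 .
\end{equation}

We fix three nonnegative smooth functions.
The function $\chi\le1$ is supported in $(-2,2)$ and equals $1$ on $[-1,1]$.
The function $\eta$ is even, is supported in $(-1,1)$, and has $\int\eta=1$.
The function $\zeta$ is supported in $(0,\frac12)$ and has $\int\zeta^2=1$.

For nonnegative measures $\mu,\nu$ on $\R$ with equal mass and finite second moments, the Wasserstein distance is defined by
\[
\dd(\mu,\nu)^2:=\min_\pi\int|x-x'|^2d\pi(x,x'),
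\]
where $\pi$ has marginals $\mu$ and $\nu$.
We use the following facts \cite[Proposition 7.1.5 and Theorem 8.3.1]{AGS08}.
The metric $\dd$ is complete.
Convergence in $\dd$ implies weak convergence and convergence of the mass and the second moment.
If a weakly continuous curve of such measures satisfies $\dt\mu+\dx(b\mu)=0$, then
\begin{equation}\label{BB}
\dd(\mu(t),\mu(t'))\le\int_t^{t'}\|b(\tau)\|_{L^2(\mu(\tau))}d\tau\qquad(t\le t').
\end{equation}

\section{Energy estimates}\label{S:energy}

Let $w\in C([1,\infty);\Sigma)$ be defined by \eqref{defw}, and put
\[
\rho:=|w|^2,\qquad E(t):=\frac12K(t)+\V(\rho(t)).
\]
The pseudo-conformal law \cite[\S7.2]{Caz03} states that
\[
\frac d{dt}\Big(\frac12\|\J u\|_{L^2}^2+t^2\V(|u|^2)\Big)=(2-\sigma)t\V(|u|^2).
\]
Since $\V(|u|^2)=t^{-\sigma}\V(\rho)$, it is equivalent to
\begin{equation}\label{diss}
tE'(t)=-\Big(1-\frac\sigma2\Big)K(t).
\end{equation}
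We also use the local conservation laws for mass and momentum, in the sense of distributions.
They follow by direct calculation for $H^2$ data, and for general data by continuous dependence in $H^1$ (see \cite[Chapters 4 and 5]{Caz03}).

\begin{lem}\label{lem:weak}
There exists a nonnegative $\rho_\infty\in L^1\cap L^{1+\sigma}$ such that $\dd(\rho(t),\rho_\infty)\to0$ as $t\to\infty$.
The function $\E(t):=E(t)-\V(\rho_\infty)$ is nonnegative and nonincreasing.
For $1\le T\le t\le t'\le\infty$, with $\rho(\infty):=\rho_\infty$, we have
\begin{equation}\label{transport}
T^\sigma\dd(\rho(t),\rho(t'))^2\lesssim\int_T^{t'}\Big(\frac T\tau\Big)^{\frac\sigma2}K(\tau)\frac{d\tau}\tau .
\end{equation}
\end{lem}

\begin{proof}
We have $\dt\rho+t^{-2}\dv\Im(\ol w\dv w)=0$ and $|\Im(\ol w\dv w)|\le\rho^{1/2}|\dv w|$.
Thus \eqref{BB} gives, for finite $t'$,
\[
\dd(\rho(t),\rho(t'))\le\int_t^{t'}\tau^{-\frac\sigma2}K(\tau)^{\frac12}\frac{d\tau}\tau ,
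\]
and \eqref{transport} follows from the Cauchy--Schwarz inequality.
Because $K\le2E(1)$, the curve $\rho(t)$ has a limit $\rho_\infty$ in $\dd$, and \eqref{transport} extends to $t'=\infty$.
Because $\V(\rho(t))\le E(1)$, the convergence also holds weakly in $L^{1+\sigma}$.
Lower semicontinuity gives $\V(\rho_\infty)\le\lim_{t\to\infty}E(t)$.
Together with \eqref{diss}, this proves the assertion about $\E$.
\end{proof}

\section{Decay estimates}\label{S:decay}

We first work on a fixed time interval $I:=[0,\frac12]$.
Let $\eps>0$ be arbitrary, let $a\colon I\to[1,\infty)$ be continuous, and let $z\in C(I;\Sigma)$ solve
\begin{equation}\label{eqz}
i\eps\ds z+\frac{\eps^2}2\dy^2z=a(s)|z|^{2\sigma}z .
\end{equation}
Until \S\ref{S:L2}, we write
\[
\rho:=|z|^2,\qquad m:=\eps\Im(\ol z\dy z),\qquad k:=\eps^2|\dy z|^2 .
\]
These satisfy
\begin{gather}
\ds\rho+\dy m=0,\qquad
\ds m+\dy\Big(k-\frac{\eps^2}4\dy^2\rho+a\sigma F(\rho)\Big)=0,\label{laws}\\
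m^2+\frac{\eps^2}4(\dy\rho)^2=\rho k.\label{CS}
\end{gather}
For $B\subset\R$, set $\K(B):=\int_I\int_Bk\,dyds$.

\begin{prop}\label{prop:obs}
There exist $c,C>0$, depending only on $\sigma_*$, with the following property.
If $0\le\nu\in L^1\cap L^{1+\sigma}$ has finite second moment and the same mass as $\rho$, then
\begin{multline*}
\int_I\zeta(s)^2\Big\{\V(\rho(s))-\V(\nu)+c\|\rho(s)^\beta-\nu^\beta\|_{L^2}^2\Big\}ds\\
\le C\K(\R)+C\sup_{s\in I}\dd(\rho(s),\nu)^2 .
\end{multline*}
\end{prop}

The proof uses the scaling
\begin{equation}\label{scaling}
z(s,x)\mapsto R^{-\frac1\sigma}z(s,y+Rx),\qquad \eps\mapsto R^{-2}\eps,
\end{equation}
which preserves \eqref{eqz}.
It multiplies densities by $R^{1-q}$, masses by $R^{-q}$, and the integrals of $k$ and $F(\rho)$ by $R^{-q-2}$.
Here we used $(q-1)\sigma=2$.
Since the scaling changes $\eps$, all estimates below must be uniform in $\eps$.

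\subsection{Spatially localized estimates}

For $y\in\R$ and $R>0$, put $\chi_{y,R}(x):=\chi(\frac{x-y}R)$ and
\begin{align*}
\br_{y,R}(s)&:=\frac{\int\chi_{y,R}\,\rho(s)\,dx}{\int\chi_{y,R}\,dx},\\
e_{y,R}(s)&:=R^{1-q}\int\chi_{y,R}\big(\rho^{1+\sigma}-\br_{y,R}^{\,1+\sigma}\big)\big(\rho-\br_{y,R}\big)dx .
\end{align*}
The quantity $e_{y,R}$ scales like $\K$.
We note that
\begin{equation}\label{mono}
(\rho^{1+\sigma}-\br^{\,1+\sigma})(\rho-\br)\ge\max(\rho,\br)^\sigma(\rho-\br)^2 .
\end{equation}

\begin{lem}\label{lem:local}
Let $B=B(y,2R)$ and $\Lambda\ge1$.
Assume that $\int_B\rho(s)\,dx\le\Lambda R^q$ for all $s\in I$.
Then
\begin{gather}
|\br_{y,R}(s)-\br_{y,R}(s')|\lesssim_\Lambda R^{q-1}\big(R^{-q-2}\K(B)\big)^{\frac12}\qquad(s,s'\in I),\label{loc0}\\
\int_I\zeta^2e_{y,R}\,ds\lesssim_\Lambda\K(B)+R^{q+2}.\label{loc1}
\end{gather}
If in addition $\br_{y,R}(s)\ge\Lambda^{-1}R^{q-1}$ for all $s\in I$, then
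\begin{equation}\label{loc2}
\int_I\zeta^2e_{y,R}\,ds\lesssim_\Lambda\K(B).
\end{equation}
\end{lem}

\begin{proof}
By \eqref{scaling}, we may take $y=0$ and $R=1$, and we omit these indices.
Let $k_B(s):=\int_Bk\,dx$.
From \eqref{CS},
\begin{equation}\label{L1}
\int_B|m|\,dx+\eps\int_B|\dx\rho|\,dx\lesssim(\Lambda k_B)^{\frac12}.
\end{equation}
The mass conservation law gives $\br'=\int\chi'm/\int\chi$, which proves \eqref{loc0}.

Define
\[
\varphi(s,x):=\int_{-\infty}^x\chi(\rho-\br)\,dx' .
\]
By the choice of $\br$, this function is supported in $B$.
Moreover,
\[
\ds\varphi=-\chi m+g,\qquad g(s,x):=\int_{-\infty}^x(\chi'm-\chi\br')\,dx',
\]
where $g$ is supported in $B$ and $|g|\lesssim(\Lambda k_B)^{1/2}$.
We have $\varphi\in C(I;H^2)\cap C^1(I;L^2)$ and, by \eqref{laws}, $m\in C(I;L^2)\cap C^1(I;H^{-2})$.
Hence we may differentiate their pairing.
Using $\int\chi(\rho-\br)=0$ in the pressure term, we obtain
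\begin{align*}
\frac d{ds}\int m\varphi
={}&\frac{a\sigma}{1+\sigma}e+\int\chi(\rho k-m^2)+\frac{\eps^2}4\int\chi(\dx\rho)^2\\
&-\br\int\chi k+\frac{\eps^2}4\int\chi'(\rho-\br)\dx\rho+\int mg .
\end{align*}
The second and third terms on the right are nonnegative.
Since $\br\lesssim\Lambda$ and $\sup_B|\rho-\br|\le\int_B|\dx\rho|$, the last three terms are $O(\Lambda k_B)$ by \eqref{L1}.
We multiply by $\zeta^2$, integrate in $s$, and use $a\ge1$.
This gives
\begin{equation}\label{virial}
\int_I\zeta^2e\,ds\lesssim_\Lambda\K(B)+\int_I\zeta k_B^{\frac12}\|\varphi\|_{L^\infty}ds .
\end{equation}
Now $\|\varphi\|_{L^\infty}\le\int\chi|\rho-\br|\lesssim\Lambda$, and \eqref{loc1} follows.
If $\br\ge\Lambda^{-1}$, then \eqref{mono} gives $\|\varphi\|_{L^\infty}\lesssim_\Lambda e^{1/2}$.
In this case Young's inequality in \eqref{virial} yields \eqref{loc2}.
\end{proof}

\subsection{Choice of the length scale and summation}

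We say that a pair $(y',r)\in\R\times[0,\infty)$ is \emph{heavy} if
\[
\max_{s\in I}\int_{B(y',r)}\rho(s)\,dx\ge r^q ,
\]
and we define
\[
h(y):=\sup\{r-|y-y'|\colon(y',r)\text{ is heavy}\}.
\]
Every pair $(y',0)$ is heavy, and the radii of heavy pairs are bounded because the mass is finite.
Thus $h$ is nonnegative, bounded, and $1$-Lipschitz.
Under \eqref{scaling} it transforms as a length.
If $r>h(y)$, the pair $(y,r)$ is not heavy.
Therefore
\begin{equation}\label{mass}
\int_{B(y,r)}\rho(s)\,dx\le r^q\qquad(s\in I,\ r\ge h(y)).
\end{equation}
Since $q>1$ and $\rho$ is continuous, $\rho$ vanishes outside $\Omega:=\{h>0\}$.

For $y\in\Omega$, let $\br_y$ and $e_y$ denote $\br_{y,R}$ and $e_{y,R}$ with $R=h(y)/4$.
By \eqref{mass}, Lemma \ref{lem:local} applies to this interval with $\Lambda=4^q$.
The next lemma shows that the set where the lower bound needed for \eqref{loc2} fails is controlled by $\K$.

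\begin{lem}\label{lem:bad}
There exists $c_0>0$ such that the set
\[
\Nc:=\Big\{y\in\Omega\colon\min_{s\in I}\br_y(s)<c_0h(y)^{q-1}\Big\}
\]
satisfies $\int_\Nc h^{q+1}dy\lesssim\K(\R)$.
\end{lem}

\begin{proof}
Set $b:=2^{-q-3}$ and $c_0:=b/8$.
Given $y\in\Omega$, choose a heavy pair $(y',r)$ with $r-|y-y'|\ge h(y)/2$, and put $R:=2r$.
Then $R\ge h(y)$ and $B(y',r)\subset B(y,R)$.
We claim that, for a sufficiently small $c_1>0$,
\begin{equation}\label{claim}
\K(B(y,2R))\le c_1R^{q+2}\quad\Longrightarrow\quad y\notin\Nc .
\end{equation}

To prove this, rescale so that $y=0$ and $R=1$.
Then $h(0)\le1$.
By \eqref{mass}, the mass in $B(0,2)$ is at most $2^q$ at all times.
At some time the mass in $B(0,1)$ is at least $2^{-q}$, so that $\br_{0,1}\ge2b$ at that time.
If $c_1$ is small, \eqref{loc0} gives $\br_{0,1}\ge b$ on $I$.
By \eqref{loc2} and \eqref{mono}, there is $s_0\in I$ with
\[
\int_{B(0,1)}|\rho(s_0)-\br_{0,1}(s_0)|\,dx\le Cc_1^{\frac12}.
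\]
Let $r_0:=b^{1/(q-1)}<1$, and require $Cc_1^{1/2}\le r_0b/4$.
Then
\begin{equation}\label{lower}
\int_{B(0,r')}\rho(s_0)\,dx\ge2r'b-Cc_1^{\frac12}\ge r'b\qquad\Big(\frac{r_0}4\le r'\le1\Big).
\end{equation}
Taking $r'=r_0$ shows that $(0,r_0)$ is heavy, so $h(0)\ge r_0$.
We may therefore take $r'=h(0)/4$ in \eqref{lower}, which gives $\br_0(s_0)\ge b/4$.
Next, \eqref{loc0} at the scale $h(0)/4\in[r_0/4,1/4]$ shows that $\br_0$ varies by $O(c_1^{1/2})$ on $I$.
For small $c_1$, we conclude that $\br_0\ge b/8\ge c_0h(0)^{q-1}$ on $I$.
This proves \eqref{claim}.

Thus each $y\in\Nc$ is the center of an interval $B(y,2R)$ with $R\ge h(y)$ and $\K(B(y,2R))>c_1R^{q+2}$.
These radii are bounded.
Vitali's covering lemma gives disjoint intervals $B(y_j,2R_j)$ from this family such that the intervals $B(y_j,10R_j)$ cover $\Nc$.
On $B(y_j,10R_j)$ we have $h\le11R_j$.
Hence
\[
\int_\Nc h^{q+1}dy\lesssim\sum_jR_j^{q+2}\lesssim\sum_j\K(B(y_j,2R_j))\le\K(\R).\qedhere
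\]
\end{proof}

We now average the density at the length $h$.
For $x\in\Omega$, set
\[
n(s,x):=\frac{16}{h(x)}\int\eta\Big(\frac{16(x'-x)}{h(x)}\Big)\rho(s,x')\,dx',
\]
and set $n:=0$ outside $\Omega$.
Let $\psi:=n^\sigma$.
By \eqref{mass}, we have $n\lesssim h^{q-1}$ and $\psi\lesssim h^2$.
In particular, $\psi$ is bounded and continuous.
For a large constant $C_0\ge1$, define
\[
G(s,x):=\sup_{x'\in\R}\big\{\psi(s,x)-\psi(s,x')-C_0(x-x')^2\big\}.
\]
Then $0\le G\le\psi$.

\begin{lem}\label{lem:comp}
If $C_0$ is large enough, depending only on $\sigma_*$, then for $s\in I$ and $y\in\Omega$,
\[
\int_{B(y,h(y)/16)}\big\{F(\rho|n)+G\rho\big\}dx\lesssim e_y(s)+h(y)^{q+2}\mathbf 1_\Nc(y).
\]
\end{lem}

\begin{proof}
Both sides scale in the same way under \eqref{scaling}, so we may assume that $y=0$ and $h(0)=1$.
Fix $s$, and write $\br=\br_0(s)$ and $e=e_0(s)$.
For $|x|\le\frac18$, we have $\frac78\le h(x)\le\frac98$, and the kernel defining $n(x)$ is supported in $B(0,\frac14)$.
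On this set of $x$, we also have $n,\br\lesssim1$.
By \eqref{mono},
\begin{equation}\label{elow}
\int_{B(0,1/4)}\max(\rho,\br)^\sigma(\rho-\br)^2dx\le e .
\end{equation}
For $|x|\le\frac1{16}$,
\[
F(\rho|n)+G\rho\lesssim1+\rho^{1+\sigma}\lesssim1+\max(\rho,\br)^\sigma(\rho-\br)^2 .
\]
This settles the case $0\in\Nc$.

Suppose that $0\notin\Nc$.
Then $\br\sim1$, and \eqref{elow} gives
\[
\omega:=\int_{B(0,1/4)}|\rho-\br|\,dx\lesssim e^{\frac12}.
\]
The kernel defining $n(x)$ has integral $1$, is bounded, and is uniformly Lipschitz in $x$.
Subtracting the constant $\br$ from $\rho$, we find
\begin{equation}\label{nlip}
|n(x)-\br|\lesssim\omega,\qquad|n(x)-n(x')|\lesssim\omega|x-x'|\qquad\Big(|x|,|x'|\le\frac18\Big).
\end{equation}
Since $\beta\le1$ and $\br\sim1$, \eqref{relF} and \eqref{nlip} yield
\[
F(\rho|n)\lesssim(\rho^\beta-\br^\beta)^2+(n^\beta-\br^\beta)^2\lesssim(\rho-\br)^2+\omega^2 .
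\]
The integral of this expression is $O(e)$.

It remains to show that $G(x)\lesssim\omega^2$ for $|x|\le\frac1{16}$, because the mass in this interval is at most $1$.
If $n(x)<\br/2$, then $\omega\gtrsim1$ by \eqref{nlip}, and $G\le\psi\lesssim\omega^2$.
Let $n(x)\ge\br/2$.
For $|x-x'|\ge\frac1{16}$, we have $\psi(x)\le C_0(x-x')^2$ if $C_0$ is large.
For $|x-x'|<\frac1{16}$, the inequality $\sigma\le1$ and \eqref{nlip} give
\[
\psi(x)-\psi(x')\le n(x)^{\sigma-1}|n(x)-n(x')|\le C\omega|x-x'|\le C^2\omega^2+(x-x')^2 .
\]
Hence $G(x)\lesssim\omega^2$ in this case as well.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:obs}]
Since $h$ is $1$-Lipschitz, Fubini's theorem gives, for $f\ge0$,
\begin{equation}\label{fubini}
\int_\Omega f\lesssim\int_\Omega\frac{dy}{h(y)}\int_{B(y,h(y)/16)}f,\qquad
\int_\Omega\frac{dy}{h(y)}\int_{B(y,h(y)/2)}f\lesssim\int_\R f .
\end{equation}
Indeed, $|x-y|<h(x)/17$ implies $|x-y|<h(y)/16$, and $|x-y|<h(y)/2$ implies $\frac12h(y)\le h(x)\le\frac32h(y)$.

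The function $F(\rho|n)+G\rho$ vanishes outside $\Omega$.
We apply \eqref{fubini} and Lemma \ref{lem:comp}, and then use \eqref{loc1} for $y\in\Nc$ and \eqref{loc2} for $y\in\Omega\setminus\Nc$.
With Lemma \ref{lem:bad}, this gives
\begin{equation}\label{sum}
\begin{aligned}
\int_I\zeta^2\int_\R\big\{F(\rho|n)+G\rho\big\}dxds
&\lesssim\int_\Omega\K\Big(B\Big(y,\frac{h(y)}2\Big)\Big)\frac{dy}{h(y)}+\int_\Nc h^{q+1}dy\\
&\lesssim\K(\R).
\end{aligned}
\end{equation}

Next, we have the pointwise identity
\[
F(\rho)-F(\nu)=F(\rho|n)-F(\nu|n)+\psi(\rho-\nu).
\]
By \eqref{relF}, there is $c>0$ with $c(\rho^\beta-\nu^\beta)^2\le F(\rho|n)+F(\nu|n)$.
Therefore
\[
\V(\rho)-\V(\nu)+c\|\rho^\beta-\nu^\beta\|_{L^2}^2\le2\int F(\rho|n)\,dx+\int\psi(\rho-\nu)\,dx .
\]
If $\pi$ is an optimal coupling of $\rho(s)$ and $\nu$, the definition of $G$ yields
\[
\int\psi(\rho-\nu)\,dx=\int\big(\psi(x)-\psi(x')\big)d\pi\le\int G\rho\,dx+C_0\dd(\rho(s),\nu)^2 .
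\]
Multiplying by $\zeta^2$, integrating in $s$, and using \eqref{sum}, we obtain the proposition.
\end{proof}

\subsection{Decay estimates in $L^2(\R)$}\label{S:L2}

We return to the notation of \S\ref{S:energy}.

\begin{prop}\label{prop:decay}
There exists $\delta=\delta(\sigma_*)\in(0,1)$ such that, for $t\ge1$,
\[
K(t)+\|\rho(t)^\beta-\rho_\infty^\beta\|_{L^2}^2\lesssim E(1)t^{-2\delta}.
\]
\end{prop}

\begin{proof}
First, we transfer Proposition \ref{prop:obs} to the interval $[T,2T]$, where $T\ge1$.
Set
\[
s=1-\frac Tt,\qquad\ell=T^{-\frac\sigma2},\qquad z(s,y)=w(t,\ell y).
\]
By \eqref{eqw}, $z$ solves \eqref{eqz} with $\eps=T^{\sigma-1}$ and $a=(t/T)^{2-\sigma}$.
We have $\int k\,dy\le4\ell^{-1}K(t)$.
The change of variables multiplies $\V$ and squared $L^2$ norms by $\ell^{-1}$, and it multiplies $\dd^2$ by $\ell^{-3}$.
Let $\mu_T$ be the probability measure on $[T,2T]$ corresponding to $\zeta(s)^2ds$, so that $d\mu_T\lesssim dt/t$.
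For every admissible $\nu$, Proposition \ref{prop:obs} becomes
\begin{multline}\label{obs}
\int\Big\{\V(\rho(t))-\V(\nu)+c\|\rho(t)^\beta-\nu^\beta\|_{L^2}^2\Big\}d\mu_T(t)\\
\le C\int_T^{2T}K\frac{dt}t+CT^\sigma\sup_{T\le t\le2T}\dd(\rho(t),\nu)^2 .
\end{multline}

Second, we prove that $\E$ decays.
Take $\nu=\rho_\infty$ in \eqref{obs}.
By Lemma \ref{lem:weak},
\[
\E(2T)\le\int\E\,d\mu_T\le C_1\int_T^\infty\Big(\frac Tt\Big)^{\frac\sigma2}K(t)\frac{dt}t ,
\]
where $C_1$ depends only on $\sigma_*$.
For $N\ge2$, the identity \eqref{diss} and $\E\ge0$ give
\[
\int_T^{NT}K\frac{dt}t\le2\big(\E(T)-\E(NT)\big),\qquad\int_{NT}^\infty K\frac{dt}t\le2\E(NT).
\]
Since $\E(NT)\le\E(2T)$, it follows that
\[
\E(NT)\le2C_1\big(\E(T)-\E(NT)\big)+2C_1N^{-\frac\sigma2}\E(NT).
\]
Fix $N$ with $2C_1N^{-\sigma_*/2}\le\frac12$.
Then
\[
\E(NT)\le\frac{4C_1}{4C_1+1}\E(T)\qquad(T\ge1).
\]
By iteration, there is $\delta=\delta(\sigma_*)\in(0,1)$ such that
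\begin{equation}\label{Edecay}
\E(T)+\int_T^\infty K\frac{dt}t\lesssim E(1)T^{-2\delta}.
\end{equation}

Third, we remove the time average.
Let $t_1\in[T,2T]$, and take $\nu=\rho(t_1)$ in \eqref{obs}.
By \eqref{transport} and \eqref{Edecay}, the right-hand side is $O(E(1)T^{-2\delta})$.
For $t\in[T,2T]$,
\begin{align*}
\V(\rho(t))-\V(\rho(t_1))&=\E(t)-\E(t_1)+\tfrac12K(t_1)-\tfrac12K(t)\\
&\ge\tfrac12K(t_1)-\tfrac12K(t)-\E(T).
\end{align*}
Using \eqref{Edecay} once more, we obtain
\[
K(t_1)+\int\|\rho(t)^\beta-\rho(t_1)^\beta\|_{L^2}^2d\mu_T(t)\lesssim E(1)T^{-2\delta}.
\]
This is the desired bound for $K$.
By the triangle inequality, it also implies
\[
\|\rho(t_1)^\beta-\rho(t_2)^\beta\|_{L^2}\lesssim E(1)^{\frac12}T^{-\delta}\qquad(t_1,t_2\in[T,2T]).
\]
Summing over dyadic intervals shows that $\rho(t)^\beta$ converges in $L^2$ at the asserted rate.
In particular, $\rho(t)$ converges in $L^{1+\sigma}$, and its limit must be the weak limit $\rho_\infty$.
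\end{proof}

\section{Wave packets}\label{S:packet}

\subsection{Construction of wave packets}

For $t\ge1$ and $v\in\R$, we define
\begin{align*}
\Psi_v(t,x)&:=\eta\big(t^{-\frac\sigma2}(x-vt)\big)e^{i\phi(t,x)},\\
\gamma(t,v)&:=t^{\frac{1-\sigma}2}\int_\R u(t,x)\ol{\Psi_v(t,x)}\,dx .
\end{align*}
Put $\theta:=t^{\frac\sigma2-1}$ and $\eta_\theta(v):=\theta^{-1}\eta(v/\theta)$.
From \eqref{defw} and \eqref{defK},
\[
\gamma(t)=\eta_\theta*w(t),\qquad\theta\|\dv w(t)\|_{L^2}=K(t)^{\frac12}.
\]
We use the elementary estimate
\begin{equation}\label{moll}
\|\eta_\theta*f-f\|_{L^r}\lesssim\theta\|\dv f\|_{L^r}\qquad(1\le r\le\infty).
\end{equation}
With Proposition \ref{prop:decay}, it shows that $\gamma$ approximates $w$:
\begin{equation}\label{approx}
\|w(t)-\gamma(t)\|_{L^2}\lesssim K(t)^{\frac12}\lesssim t^{-\delta}.
\end{equation}

\subsection{Testing by wave packets}

Define $r\in(1,2)$ by $\frac1r=\frac12+\frac\sigma{1+\sigma}$.

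\begin{prop}\label{prop:ode}
For $t\ge1$, we have
\[
i\dt\gamma=t^{-\sigma}\rho_\infty^\sigma\gamma+R_1+R_2,\qquad
\|R_1(t)\|_{L^2}+\|R_2(t)\|_{L^r}\lesssim t^{-\sigma(1+\delta)} .
\]
\end{prop}

\begin{proof}
Since $\dt\eta_\theta=(1-\frac\sigma2)t^{-1}\dv(v\eta_\theta)$, equation \eqref{eqw} gives the stated identity with
\begin{align*}
R_1&:=\frac it\Big(1-\frac\sigma2\Big)(v\eta_\theta)*\dv w-\frac1{2t^2}(\dv\eta_\theta)*\dv w,\\
R_2&:=t^{-\sigma}\big\{\eta_\theta*(\rho^\sigma w)-\rho_\infty^\sigma\gamma\big\}.
\end{align*}
By Young's inequality and $t^{-2}\theta^{-2}=t^{-\sigma}$,
\[
\|R_1\|_{L^2}\lesssim(t^{-1}+t^{-\sigma})K^{\frac12}\lesssim t^{-\sigma-\delta}.
\]
For the nonlinear error, we write
\[
t^\sigma R_2=\big\{\eta_\theta*(\rho^\sigma w)-\rho^\sigma w\big\}+(\rho^\sigma-\rho_\infty^\sigma)w+\rho_\infty^\sigma(w-\gamma).
\]
The functions $\rho^\sigma$ and $\rho_\infty^\sigma$ are bounded in $L^{(1+\sigma)/\sigma}$, and $|\dv(\rho^\sigma w)|\lesssim\rho^\sigma|\dv w|$.
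By H\"older's inequality, \eqref{moll}, and \eqref{approx}, the first and third terms are $O(t^{-\delta})$ in $L^r$.
Since $\sigma\le\beta$, we have $|\rho^\sigma-\rho_\infty^\sigma|\le|\rho^\beta-\rho_\infty^\beta|^{\sigma/\beta}$.
Hence Proposition \ref{prop:decay} and $\beta\le1$ yield
\[
\|(\rho^\sigma-\rho_\infty^\sigma)w\|_{L^r}\le\|\rho^\beta-\rho_\infty^\beta\|_{L^2}^{\sigma/\beta}\|w\|_{L^2}\lesssim t^{-\sigma\delta}.\qedhere
\]
\end{proof}

\section{Proof of the main theorems}\label{S:proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Set $A:=\rho_\infty^{1/2}$.
Then \eqref{main1} is Proposition \ref{prop:decay}, and it determines $A$ uniquely.

Convergence in $\dd$ gives $\|A\|_{L^2}=\|u_0\|_{L^2}$ and $\|vw(t)\|_{L^2}\to\|vA\|_{L^2}$.
From \eqref{defw},
\[
H(u_0)=\frac12\big\|ivw+t^{-1}\dv w\big\|_{L^2}^2+t^{-\sigma}\V(\rho(t)).
\]
Since $t^{-1}\|\dv w\|_{L^2}\to0$, we obtain
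\begin{equation}\label{energy}
\|vA\|_{L^2}^2=2H(u_0)=\lim_{t\to\infty}\|\dx u(t)\|_{L^2}^2 .
\end{equation}

Next, let $g:=|w(t)|-A$.
The pointwise inequality $|g|^{1+\sigma}\le\big||w|^{1+\sigma}-A^{1+\sigma}\big|$ gives $\|g\|_{L^{2+2\sigma}}\lesssim t^{-\delta/2}$.
We also have $\|vg\|_{L^2}\lesssim1$.
Splitting the line at $|v|=L\ge1$, we find
\[
\|g\|_{L^2}\lesssim L^{\frac14}t^{-\frac\delta2}+L^{-1}.
\]
The choice $L=t^{2\delta/5}$ proves \eqref{main2}.

Finally, we prove \eqref{main3}.
Set
\[
f:=w(t')e^{i\Phi(t')}-w(t)e^{i\Phi(t)},\qquad X:=t^{-\delta}+\int_t^{t'}\tau^{-\sigma(1+\delta)}d\tau .
\]
Since $f$ is bounded in $L^2\cap L^{2+2\sigma}$, we may assume that $X\le1$.
For almost every $v$, Proposition \ref{prop:ode} gives
\[
i\dt(\gamma e^{i\Phi})=(R_1+R_2)e^{i\Phi}.
\]
Integrating in time and using \eqref{approx}, we can write $f=f_1+f_2$ with $\|f_1\|_{L^2}+\|f_2\|_{L^r}\lesssim X$.
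For $M\ge1$, we have $\|f\mathbf 1_{\{|f|\le M\}}\|_{L^{r'}}\lesssim M$.
Therefore
\begin{align*}
\|f\|_{L^2}^2&\le\int_{\{|f|\le M\}}(|f_1|+|f_2|)|f|\,dv+M^{-2\sigma}\|f\|_{L^{2+2\sigma}}^{2+2\sigma}\\
&\lesssim MX+M^{-2\sigma}.
\end{align*}
Taking $M=X^{-1/(1+2\sigma)}$ yields \eqref{main3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Apply Theorem \ref{thm1} with $\sigma_*=\frac12$ and $\delta=\delta(\frac12)$, and set
\[
\sigma_0:=\frac1{1+\delta}\in\Big(\frac12,1\Big),\qquad
\kappa:=\frac\sigma{1+2\sigma}\big(\sigma(1+\delta)-1\big).
\]
For $\sigma_0<\sigma<1$, we have $0<\sigma(1+\delta)-1<\delta$, so $0<\kappa<\delta/3$.
The integral in \eqref{main3} converges as $t'\to\infty$.
Hence there is $W\in L^2$ with
\begin{equation}\label{limit}
\|w(t)e^{i\Phi(t)}-W\|_{L^2}\lesssim t^{-\kappa}.
\end{equation}
By \eqref{main2}, $|W|=A$.
In view of \eqref{defw}, this proves the formula in physical space.
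Any $W$ satisfying that formula has modulus $A$, and is then the limit in \eqref{limit}.
Thus $W$ is unique.

Let $M_t$ denote multiplication by $e^{ix^2/2t}$.
The explicit kernel of $e^{it\dx^2/2}$ gives
\[
e^{\frac i2t\xi^2}\widehat u(t)=\mathcal FM_t^{-1}\mathcal F^{-1}w(t).
\]
Since $|e^{-ix^2/2t}-1|\le t^{-1/2}|x|$ and $1-\sigma<\delta$, the first estimate in \eqref{main1} implies
\[
\big\|e^{\frac i2t\xi^2}\widehat u(t)-w(t)\big\|_{L^2}\le t^{-\frac12}\|\dv w(t)\|_{L^2}\lesssim t^{\frac{1-\sigma}2-\delta}\le t^{-\frac\delta2}.
\]
Together with \eqref{limit}, this shows that $\|\mathrm{err}_\xi\|_{L^2}\lesssim t^{-\kappa}$.

It remains to treat the weighted error.
The functions $W_t:=e^{it\xi^2/2+i\Phi(t,\xi)}\widehat u(t,\xi)$ converge to $W$ in $L^2$.
By \eqref{energy}, $\|\xi W_t\|_{L^2}=\|\dx u(t)\|_{L^2}\to\|\xi W\|_{L^2}$.
Hence $\xi W_t$ converges to $\xi W$ weakly in $L^2$ with convergence of the norms, and so it converges strongly.
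This is the assertion $\|\xi\,\mathrm{err}_\xi\|_{L^2}\to0$.
\end{proof}

\end{document}
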